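# Limit motives of Calabi–Yau threefolds and the conjecture of Candelas, de la Ossa and van Straten

Claude

*Autonomous unpublished manuscript*

**Abstract.** Candelas, de la Ossa and van Straten conjectured that the limiting Frobenius matrix of a one-parameter family of Calabi–Yau threefolds, at a point of maximal unipotent monodromy, is governed by a rational multiple of $\zeta_p(3)$. We prove this for every such family over $\mathbb Q(t)$ and all but finitely many $p$. We also prove that the limiting complex period is the same rational multiple of $\zeta(3)$. Both results come from a structure theorem for the limit motive of any maximally degenerating threefold of Kodaira dimension zero.

## 1. Introduction

### 1.1. The problem

Put $\theta=t\,d/dt$, and consider an operator
$$L=\theta^4+a_1\theta^3+a_2\theta^2+a_3\theta+a_4,\qquad a_i\in\mathbb Q(t),\quad a_i(0)=0.\tag{1}$$
Its standard solutions $y_0,\dots,y_3$ are defined by
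$$y(t,x)=\sum_{j=0}^3y_j(t)x^j=t^x(1+O(t)).$$
All series in $x$ are taken modulo $x^4$.

Let $\mathcal O_p=\mathbb Z_p[t,1/\delta]^\wedge[1/p]$. Here $\delta\in\mathbb Z[t]$ satisfies $p\nmid\delta(0)$ and may be enlarged. A *Frobenius structure* on $L$ is an operator $\mathcal A=\sum_{j=0}^3A_j\theta^j$, with $A_j\in\mathcal O_p$ and $A_0(0)=1$, such that $\mathcal A(y(t^p))$ is a solution of $L$ whenever $y$ is. Set
$$\alpha_j=A_j(0),\qquad \alpha(x)=\sum_j\alpha_jx^j.$$
We normalise $\zeta_p$ by $\log\Gamma_p(x)=\Gamma_p'(0)x-\sum_{m\ge2}\zeta_p(m)x^m/m$.

Suppose that $L$ is the Picard–Fuchs operator of a family of Calabi–Yau threefolds, with $t$ suitably scaled. Candelas, de la Ossa and van Straten [COS, §4.4] conjectured that
$$\alpha_1=\alpha_2=0,\qquad \alpha_3\in\mathbb Q\,\zeta_p(3).$$
We follow the formulations in [BV, §1] and [BLP, §1.1]. The complex analogue predicts that the corresponding limiting period lies in $\mathbb Q\,\zeta(3)$. It is a case of a conjecture of Green, Griffiths and Kerr; see [dSKP, Conjecture 2.4 and §3].

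### 1.2. Previous results

To my knowledge, the assertions about $\zeta_p(3)$ and $\zeta(3)$ were known only for explicitly given classes of families.

- Shapiro [Sh] proved the $p$-adic statement for the quintic.
- Beukers and Vlasenko [BV] proved it for the simplicial and hyperoctahedral families, together with analogues in all dimensions.
- Asakura and Hagihara [AH], extending work of Kedlaya, computed the Frobenius structure of hypergeometric equations.
- The complex statement follows from Iritani's mirror theorem for toric complete intersections [Ir]. Further examples are in [dSKP].
- Kim and Yang [KY] related $\zeta(3)$ to the limit motive, assuming a form of mirror symmetry.

For general families, Vologodsky [Vo] used the limit 1-motive to compare the complex and $p$-adic canonical coordinates. This corresponds to the constant $c$ below. Bai, Lee and Pomerleano [BLP] recently proved an A-model analogue of the $p$-adic conjecture.

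### 1.3. Results

Let $X$ be a smooth, projective, geometrically connected threefold over $\mathbb Q(t)$. Let $N$ be the logarithm of the unipotent part of the monodromy at $t=0$. Let $W$ be its weight filtration on $H^3$, centred at 3. Consider the following condition.

> **(T)** There is an idempotent correspondence $e\in CH^3(X\times X)_{\mathbb Q}$ such that $N^3\ne0$ on $eH^3$ and $\mathrm{Gr}^W_3(eH^3)=0$.

For a maximally unipotent family of Calabi–Yau threefolds with $h^{2,1}=1$, condition (T) holds automatically with $e=1$. It also holds when the rank four piece is cut out by a finite group or another idempotent correspondence. With $e=1$, it holds for any $h^{2,1}$ when the limit of $H^3$ is Hodge–Tate.

**Theorem A.** *Suppose that $X$ has Kodaira dimension zero and satisfies (T). Suppose that the minimal Picard–Fuchs operator $L$ of a nonzero $\omega\in H^0(X,\Omega^3)$ has the form (1). Then there are $r\in\mathbb Q$ and a real number $c>0$, with $c^m\in\mathbb Q$ for some $m\ge1$, such that the following hold.*

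*(a) Up to a common nonzero constant factor, the $\mathbb Q$-vector space of periods of $\omega$ has the basis*
$$(2\pi i)^{-j}\,[x^j]\Big(c^x\big(1+r\zeta(3)x^3\big)\,y(t,x)\Big),\qquad 0\le j\le 3.$$

*(b) For all but finitely many $p$, the operator $L$ has a unique Frobenius structure, and*
$$\alpha(x)=\exp\big((1-p^{-1})\log_p(c)\,x\big)\,\big(1+r\zeta_p(3)x^3\big).$$

The constant $c$ records the scaling of $t$: pulling back by $t\mapsto bt$, with $b>0$, multiplies it by $b$. The coordinate is canonically normalised when $c=1$. In that case (b) reads
$$\alpha_1=\alpha_2=0,\qquad\alpha_3=r\zeta_p(3).$$
In the same case, (a) shows that the monodromy matrices in the basis $y_j/(2\pi i)^j$ have entries in $\mathbb Q[\zeta(3)/(2\pi i)^3]$.

Mirror symmetry predicts that $r$ is the Euler characteristic of a mirror divided by its degree. We do not construct mirrors. However, the same $r$ occurs in (a) and (b), so the $p$-adic prediction holds whenever the classical one does. We make no claim about operators that are not known to come from geometry.

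The geometric input is the following theorem. The limit motive $\Psi$ is defined in §3.

**Theorem B.** *Let $\Psi$ be the limit motive of a projective semistable degeneration of threefolds of Kodaira dimension zero, defined over a field $k\subset\mathbb C$. Assume that $N^3\neq0$ on $H^3$.*

*(a) Over $\bar k$, the motive $\Psi$ lies in the thick subcategory generated by $\mathbb Q$, $\mathbb Q(-3)$ and the motives $h(\Gamma)(-1)$, where $\Gamma$ runs over smooth projective curves.*

*(b) Let $e$ be an idempotent correspondence on the generic fibre with $\mathrm{Gr}_3^W(eH^3)=0$. Then $e\Psi$ is a mixed Tate motive over a finite extension of $k$.*

No conjecture on algebraic cycles is assumed.

### 1.4. Method

Ünver [Un] realises Deligne's tangential base points in crystalline theory by pulling back to a log point. To prove the pentagon relation, he computes at such a base point by taking a limit of ordinary fibres at $t=p^n$, with the branch $\log p=0$. In §5 we apply this idea to the Gauss–Manin isocrystal, which is only locally unipotent. It identifies the limiting Frobenius with the crystalline Frobenius of the limit motive.

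To control that motive we work modulo Tate twists, as in the birational motives of Kahn and Sujatha. We show that klt singularities are invisible there. By Kollár and Xu, the strata of a maximally degenerate minimal model are rationally connected. Duality then leaves only motives of curves, because the dimension is three.

Throughout, $\pm$ denotes a sign depending only on conventions, and not on the family. These signs are eliminated in §6.

## 2. Klt singularities modulo Tate twists

We use motives with rational coefficients and their six operations [CD]. In this section the ground field is algebraically closed of characteristic zero.

For a variety $Z$ with structure map $\pi$, put $h(Z)=\pi_*\mathbb Q$ and $h_c(Z)=\pi_!\mathbb Q$. Angle brackets denote the thick subcategory generated by a class of objects. Let
$$\mathcal E=\langle h(T):T\text{ smooth projective}\rangle .$$
It contains every $h_c(Z)$, and $\mathcal E(-1)\subset\mathcal E$. Call a morphism a *0-equivalence* if its cone lies in $\mathcal E(-1)$.

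Call a proper morphism $g:A\to B$ *acyclic* if $h_c(Z)\to h_c(g^{-1}Z)$ is a 0-equivalence for every locally closed $Z\subset B$. Localisation triangles and the octahedral axiom give two rules.

- **(A1)** Acyclicity can be checked over the strata of a stratification of $B$. In particular, finite bijective morphisms are acyclic.
- **(A2)** If $g$ is acyclic and $g':B\to B'$ is proper, then $g'$ is acyclic if and only if $g'g$ is.

**Lemma 2.1.** *Let $i:D\to A$ be a nowhere dense closed subset of a smooth variety. Then $i_*i^!\mathbb Q_A$ lies in the thick subcategory generated by the objects $q_*\mathbb Q_T(-m)$, where $T$ is smooth, $q:T\to A$ is projective and $m\ge1$.*

*Proof.* By resolution of singularities and induction on dimension, $i_*\mathbb Q_D$ lies in the thick subcategory generated by such $q_*\mathbb Q_T$ with $\dim T<\dim A$. Apply $\underline{\mathrm{Hom}}(-,\mathbb Q_A)$. It sends $i_*\mathbb Q_D$ to $i_*i^!\mathbb Q_A$. It sends $q_*\mathbb Q_T$ to $q_*\mathbb Q_T(-m)[-2m]$, with $m=\dim A-\dim T$. ∎

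The next lemma is a relative form of the Bloch–Srinivas decomposition of the diagonal.

**Lemma 2.2.** *A surjective morphism $g:A\to B$ of smooth projective varieties with rationally connected general fibre is acyclic.*

*Proof.* For $q:Z\to S$ proper and $S$ smooth, we have
$$\mathrm{Hom}(q_*\mathbb Q_Z,\mathbb Q_S)=CH_{\dim S}(Z)_{\mathbb Q}.$$
This is compatible with restriction to open subsets and with proper push-forward.

Let $u:\mathbb Q_B\to g_*\mathbb Q_A$ be the unit. A multisection divided by its degree gives a map $v$ with $vu=1$. The cone $K$ of $u$ is therefore the image of the idempotent $\varepsilon=1-uv$.

Put $d=\dim A$. By adjunction and proper base change, $\varepsilon$ is a class in $CH_d(A\times_BA)_{\mathbb Q}$. Since $\varepsilon u=0$, its restriction to $\operatorname{Spec}k(A)\times_BA$ is a zero-cycle of degree zero. By rational connectedness this zero-cycle vanishes with rational coefficients.

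Hence the composite of $\varepsilon$ with $g_*\mathbb Q_A\to g_*j_*\mathbb Q$ vanishes for some dense open immersion $j$. If $i$ is the closed complement, then $\varepsilon$ factors through $g_*i_*i^!\mathbb Q_A$. So $K$ is a direct summand of that object.

Now restrict to $Z\subset B$ and take the direct image with compact supports. The generators in Lemma 2.1 give $h_c(T\times_BZ)(-m)$, which lies in $\mathcal E(-1)$. ∎

A normal projective variety is *of klt type* if it carries a $\mathbb Q$-boundary that makes it a klt pair.

**Theorem 2.3.** *A surjective morphism $g:A\to B$ of projective varieties of klt type, with rationally connected general fibre, is acyclic.*

The proof follows the strategy used for dual complexes in [dFKX]. Burke [Bu] has closely related results on resolutions of klt singularities.

*Proof.* We use induction on $n=\dim A$. The case $n=0$ is trivial.

**Reduction.** It suffices to show that each variety of klt type of dimension $n$ has one acyclic projective resolution. Indeed, any two resolutions are dominated by a third, so Lemma 2.2 and (A2) then show that all projective resolutions are acyclic. Choose compatible resolutions $A'\to B'$ of $A$ and $B$. The maps $A'\to B'\to B$ and $A'\to A$ are acyclic, so $g$ is acyclic by (A2).

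**A minimal model program.** Let $(B,\Delta)$ be klt of dimension $n$. Choose a log resolution $\pi:Y\to B$ whose exceptional locus $E=\sum E_i$ supports a $\pi$-ample divisor $H=-\sum h_iE_i$. Perturb the $h_i$ so that they are linearly independent over $\mathbb Q$. With $\Delta_Y=\pi_*^{-1}\Delta+E$, we have
$$K_Y+\Delta_Y=\pi^*(K_B+\Delta)+G,\qquad G=\sum g_iE_i,\quad g_i\in\mathbb Q_{>0}.$$

Run the program over $B$ with scaling of $H$, in Kollár's sense [Ko2, Theorem 2]. Its models are the relative ample models of $G+sH$ as $s$ decreases. They exist and are finite in number by [BCHM]. For small $s>0$ the divisor $G+sH$ is effective and exceptional, so the last model is $B$.

By Kollár's theorem, each model $(Y^j,\Delta^j)$ is dlt, and all components of its exceptional divisor $E^j=\lfloor\Delta^j\rfloor$ are $\mathbb Q$-Cartier. Each step has the form
$$Y^j\xrightarrow{\ \phi\ }Z\xleftarrow{\ \phi^+\ }Y^{j+1}.$$
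Here $-G$ is $\phi$-ample, $G$ is $\phi^+$-ample, and $\phi^+$ is small or an isomorphism. For some $s>0$, the divisor $G+sH$ is numerically trivial over $Z$. We use the same letters for divisors and their transforms.

The exceptional locus of $\phi$ lies in a single component of $E^j$. To see this, let $C$ be a contracted curve. Then
$$\sum_i h_i\frac{E_i\cdot C}{G\cdot C}=\frac1s .$$
By linear independence, the rational numbers $(E_i\cdot C)/(G\cdot C)$ do not depend on $C$. The model $Y^j$ carries an exceptional divisor that is ample over $B$, and this divisor is anti-effective by the negativity lemma. So some $E_i$ is negative on every $C$, and therefore contains every $C$. The same argument applies to $\phi^+$.

By (A2), it remains to prove that $\phi$ and $\phi^+$ are acyclic.

**The contractions.** Let $S$ be any component of $E^j$. For small rational $\epsilon>0$, the pair $(Y^j,\Delta^j-\epsilon(E^j-S))$ is plt, and its log canonical divisor is anti-ample over $Z$. Adding a general ample $\mathbb Q$-divisor gives a plt pair $(Y^j,S+\Theta)$ with
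$$K_{Y^j}+S+\Theta\sim_{\mathbb Q,Z}0.\tag{2}$$

First take $S\supset\mathrm{Ex}(\phi)$, and let $S\to T\to\phi(S)$ be the Stein factorisation. By adjunction, $S$ is normal and of klt type. The general fibre of $S\to T$ is klt log Fano, hence rationally connected [Zh].

Ambro's theorem [Am, Theorem 0.2] says that the base of a contraction of a projective klt pair is of klt type if the log canonical divisor is $\mathbb Q$-linearly a pull-back. By (2), it applies to $T$. So $S\to T$ is acyclic by induction.

Since $\phi^{-1}\phi(S)=S$ and $\phi$ has connected fibres, $T\to\phi(S)$ is bijective. Away from $\phi(S)$, the map $\phi$ is an isomorphism. By (A1) and (A2), $\phi$ is acyclic.

Next, if $\phi^+$ is not an isomorphism, choose $S$ whose transform $S^+$ contains $\mathrm{Ex}(\phi^+)$. By (2), the pair $(Y^{j+1},S^++\Theta^+)$ is crepant to $(Y^j,S+\Theta)$. It is therefore plt, with log canonical divisor $\mathbb Q$-linearly trivial over $Z$. The map $S^+\to\phi^+(S^+)$ is birational because $\phi^+$ is small. The preceding argument now shows that $\phi^+$ is acyclic. ∎

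## 3. The limit motive

Let $C$ be a smooth curve over $k\subset\mathbb C$. Let $t$ be a function on $C$ whose only zero is a simple zero at $0\in C(k)$. Write $i:\{0\}\to C$ and $j:U=C\setminus\{0\}\to C$.

Let $f:\mathcal Y\to C$ be projective with geometrically connected three-dimensional fibres, and smooth over $U$. Assume that $\mathcal Y$ is smooth and that $Y=f^{-1}(0)$ is a reduced simple normal crossings divisor.

Let $\mathcal K$ be the Kummer motive of $t$ on $U$, an extension of $\mathbb Q(-1)$ by $\mathbb Q$. Define
$$\chi_n=i^*j_*\big(f_*\mathbb Q|_U\otimes\mathrm{Sym}^n\mathcal K\big),\qquad\Psi=\operatorname{colim}_n\chi_n .$$
This is Ayoub's unipotent nearby cycle motive. By [Ay1, Chapter 3] and [Ay2, §§10–11], it is a geometric motive with a monodromy operator $N:\Psi\to\Psi(-1)$. There are triangles
$$\chi_n\longrightarrow\Psi\xrightarrow{N^{n+1}}\Psi(-n-1).\tag{3}$$
Correspondences on the generic fibre extend over $U$ after shrinking it. They act on $\Psi$ and commute with $N$.

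**Lemma 3.1.** *The Hodge realisation of $\Psi$ has as its cohomology the limit mixed Hodge structures $H^q_{\lim}$ for the coordinate $t$. Its $p$-adic realisation has as its cohomology the fibres of $R^qf_*\mathbb Q_p$ at the tangential base point $\partial/\partial t$. In both cases $N$ realises to $\pm$ the logarithm of monodromy.*

*Proof.* Both realisations commute with the six operations [Tu, Ay2]. On a local system with unipotent monodromy and limit fibre $H$, the functor $i^*j_*$ is computed by the complex $[H\xrightarrow{N}H(-1)]$.

The limit fibre of $\operatorname{colim}\mathrm{Sym}^n\mathcal K$ is $\bigoplus_{n\ge0}\mathbb Q(-n)$, and monodromy acts on it by lowering $n$. The total monodromy operator on $\bigoplus_{n\ge0}H(-n)$ is therefore surjective. Its kernel projects isomorphically to the summand $H$. On that kernel, the monodromy operators of the two tensor factors are negatives of each other. ∎

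For the rest of this section we work over $\bar k$. Put $M^*=M^\vee(-3)$.

**Lemma 3.2.** *The motive $\Psi$ lies in $\mathcal E$, and there is a 0-equivalence $h(Y)\to\Psi$. Moreover, $\Psi^*$ is a direct summand of $\Psi[6]$.*

*Proof.* Localisation on $\mathcal Y$ and Lemma 2.1 give a 0-equivalence $h(Y)\to\chi_0$. So $\chi_0\in\mathcal E$. Each $\chi_n$ is an iterated extension of $\chi_0,\dots,\chi_0(-n)$, so it also lies in $\mathcal E$.

Motivic cohomology vanishes in negative weights. Hence, for geometric motives $M_1,M_2$ and $n\gg0$,
$$\mathrm{Hom}(M_1,M_2(-n)[q])=0\quad\text{for all }q.\tag{4}$$
In particular $N^{n+1}=0$ for large $n$, and (3) gives
$$\chi_n\cong\Psi\oplus\Psi(-n-1)[-1].$$
Thus $\Psi\in\mathcal E$. Triangle (3) for $n=0$ then shows that $\chi_0\to\Psi$ is a 0-equivalence.

Verdier duality exchanges $i^*j_*$ with $i^!j_!=i^*j_*[-1]$. Poincaré duality and the identity $(\mathrm{Sym}^n\mathcal K)^\vee=\mathrm{Sym}^n\mathcal K(n)$ therefore give
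$$\chi_n^\vee\cong\chi_n(n+4)[7].$$
So $\Psi^\vee$ is a direct summand of $\Psi(n+4)[7]\oplus\Psi(3)[6]$. For large $n$, (4) shows that the first summand has no nonzero map to $\Psi^\vee$. Hence $\Psi^\vee$ is a direct summand of the second. ∎

Put $\mathcal B=\langle\mathbb Q,\mathcal E(-1)\rangle$.

**Proposition 3.3.** *If the generic fibre has Kodaira dimension zero and $N^3\ne0$ on $H^3$, then $\Psi\in\mathcal B$.*

*Proof.* Compactify $C$ and $\mathcal Y$ smoothly, and run the minimal model program over $C$. By abundance for threefolds and [HX], it ends with a terminal $\mathbb Q$-factorial model $\mathcal X$ such that $K_{\mathcal X}\sim_{\mathbb Q,C}0$. Since $Y$ is a fibre, this is also a $(K_{\mathcal Y}+Y)$-program. So $(\mathcal X,X_0)$ is dlt, where $X_0$ is the fibre over $0$.

Apply Theorem 2.3 to a common resolution of $\mathcal X$ and $\mathcal Y$, and restrict over $0$. Together with Lemma 3.2, this connects $\Psi$ to $h(X_0)$ by a chain of 0-equivalences.

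Let $S_i$ be the components of $X_0$. Each intersection $S_I=\bigcap_{i\in I}S_i$ is a disjoint union of normal varieties of dimension $4-|I|$, called strata. Each stratum $Z$ carries a dlt boundary $\Delta_Z$ with $K_Z+\Delta_Z\sim_{\mathbb Q}0$, whose lc centres are the smaller strata contained in $Z$ [Ko1, 4.16 and 4.19]. In particular, $Z$ is of klt type [KM, 2.43]. By Mayer–Vietoris, $h(X_0)$ is an iterated extension of the objects $h(S_I)[1-|I|]$.

We claim that some stratum is a point. The functor $\mathrm{Gr}_0^WH^*$ kills $\mathcal E(-1)$. By Theorem 2.3 it takes the same value on a stratum as on its resolution, namely $\mathbb Q$ in degree zero. On the other hand,
$$\mathrm{Gr}_0^WH^3(X_0)\cong\mathrm{Gr}_0^WH^3_{\lim}\ne0,$$
because $N^3\neq 0$. So $S_I\ne\emptyset$ for some $I$ with $|I|=4$, which proves the claim.

All minimal strata are birational to each other [Ko1, 4.40]. Hence every stratum contains a point stratum. Every lc centre of a log Calabi–Yau pair dominates the base of its maximal rationally connected fibration [KX, §18 and Proposition 19]. So every stratum $Z$ is rationally connected.

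By Theorem 2.3, the map $\mathbb Q\to h(Z)$ is a 0-equivalence. Thus $h(X_0)\in\mathcal B$, and so $\Psi\in\mathcal B$. ∎

Let $\mathcal E_{\le1}$ be the thick subcategory generated by the motives of smooth projective curves.

**Lemma 3.4.** *Suppose that $M$ and $M^*$ lie in $\mathcal B$. Then $M$ is an iterated extension of an object of $\langle\mathbb Q\rangle$, an object $Q(-1)$ with $Q\in\mathcal E_{\le1}$, and an object of $\langle\mathbb Q(-3)\rangle$. If moreover $\mathrm{Gr}_3^WH^*(M)=0$, then $M$ is mixed Tate.*

*Proof.* For $M\in\mathcal B$, the complex $R\mathrm{Hom}(\mathbb Q,M)$ has finite-dimensional total cohomology, and the evaluation map $R\mathrm{Hom}(\mathbb Q,M)\otimes\mathbb Q\to M$ is a 0-equivalence. Indeed, these properties define a thick subcategory. It contains $\mathbb Q$. It also contains $\mathcal E(-1)$, on which $R\mathrm{Hom}(\mathbb Q,-)$ vanishes.

We obtain a triangle
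$$T_1\to M\to M_1,\qquad T_1\in\langle\mathbb Q\rangle,\quad M_1\in\mathcal E(-1).$$
Since $M_1^*\in\mathcal B$, we also obtain a triangle
$$T_2\to M_1^*\to M_2,\qquad T_2\in\langle\mathbb Q\rangle,\quad M_2\in\mathcal E(-1).$$
The dual triangle $M_2^*\to M_1\to T_2^*$ shows that $M_2^*\in\mathcal E(-1)$. Put $Q=M_2^*(1)$. Then $Q$ and $Q^\vee(-1)=M_2(1)$ both lie in $\mathcal E$.

The duals of the objects of $\mathcal E$ form Voevodsky's category $DM_{\rm gm}^{\rm eff}$. So both $Q^\vee$ and $Q(1)$ are effective in his sense. The cancellation theorem gives
$$Q(1)=\underline{\mathrm{Hom}}_{\rm eff}(Q^\vee,\mathbb Q(1)).$$
By [BK, §6], the functor $\underline{\mathrm{Hom}}_{\rm eff}(-,\mathbb Q(1))$ sends $DM^{\rm eff}_{\rm gm}$ into the subcategory generated by the homological motives of curves. That subcategory is $\mathcal E_{\le1}(1)$. So $Q\in\mathcal E_{\le1}$, which proves the first assertion.

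By [Or], $\mathcal E_{\le1}(1)$ is the bounded derived category of 1-motives up to isogeny, and that abelian category has cohomological dimension at most one. So $Q(1)$ is a direct sum of shifts of 1-motives. Their lattice and torus parts are Tate. A nonzero abelian part would contribute to $\mathrm{Gr}^W_3H^*(Q(-1))=\mathrm{Gr}^W_3H^*(M)$. This proves the second assertion. ∎

**Proof of Theorem B.** By Proposition 3.3 and Lemma 3.2, every direct summand of $\Psi$ satisfies the hypothesis of Lemma 3.4. This proves (a).

In particular, the only odd weight that can occur in $H^*_{\lim}$ is 3. Up to a Tate twist, the monodromy operator identifies $\mathrm{Gr}^W_3H^q_{\lim}$ with $\mathrm{Gr}^W_{2q-3}H^q_{\lim}$. So weight 3 can occur only when $q=3$.

Under the hypothesis of (b), Lemma 3.4 therefore shows that $e\Psi$ is mixed Tate over $\bar k$. By continuity of geometric motives, it is mixed Tate over a finite extension. ∎

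## 4. A mixed Tate motive of rank four

In §§4–5, the pair $(X,\omega)$ is as in Theorem A. We assume in addition that $X$ has a projective semistable model at $t=0$. This assumption is removed in §6.

### 4.1. The connection and the local system

Let $\mathcal H$ be the canonical logarithmic extension of $H^3_{\rm dR}$. Let $\mathcal H_0$ be its fibre at $0$, and $R$ the residue of $\nabla_\theta$.

By (1), the sections $\omega,\theta\omega,\theta^2\omega,\theta^3\omega$ span a logarithmic connection $\mathcal V$ with nilpotent residue. Canonical extension is exact, so $\mathcal V$ is a subbundle of $\mathcal H$ near $0$. Its fibre $\mathcal V_0$ has the basis $R^j\omega_0$, $0\le j\le3$.

Kodaira dimension zero forces $h^{3,0}=1$. So $\omega_0$ spans $F^3\mathcal H_0$, and $N^3$ has rank one.

There is a unique formal isomorphism $P(t):\mathcal H_0[[t]]\to\widehat{\mathcal H}$ such that
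$$P(0)=1,\qquad\nabla_\theta(Pv)=P(Rv)\quad(v\in\mathcal H_0).$$
It preserves $\mathcal V$. By the definition of the standard solutions,
$$t^RP^{-1}\omega=y(t,R)\,\omega_0.\tag{5}$$

Let $V\subset R^3f_*\mathbb Q$ be the span of the monodromy translates of the line $\operatorname{im}N^3$. Then $V\subset eH^3$ by (T), and $V_{\mathbb C}\subset\mathcal V^\nabla$.

The local system $\mathcal V^\nabla$ is semisimple by Deligne's theorem. It is indecomposable because $N$ has a single Jordan block on it. So it is irreducible, and $V_{\mathbb C}=\mathcal V^\nabla$ has rank four.

By its definition, $V\otimes\mathbb Q_p$ is stable under the arithmetic fundamental group. Let $V_p$ be its fibre at $\partial/\partial t$, a representation of $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$.

### 4.2. Principal pairs

For a number field $k$, let $MT(k)$ be the Tannakian category of mixed Tate motives [DG]. It is the heart of a $t$-structure on the triangulated category of Tate motives.

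It has a graded fibre functor $\mathrm{gr}=\bigoplus\mathrm{gr}^i$, where $\mathrm{gr}^i$ is the multiplicity space of $\mathbb Q(-i)$. Its Tannaka group is $\mathbb G_m\ltimes\mathsf U$, with $\mathsf U$ pro-unipotent. The characters of $\operatorname{Lie}\mathsf U$ of degree $j$ form the space
$$\mathrm{Ext}^1(\mathbb Q,\mathbb Q(j))=K_{2j-1}(k)_{\mathbb Q}.$$

A *principal pair* is an object $M$ with graded pieces $\mathbb Q,\mathbb Q(-1),\mathbb Q(-2),\mathbb Q(-3)$, together with a map $N:M\to M(-1)$ such that $N^3\ne0$.

The centraliser of $N$ on $\mathrm{gr}\,M$ is $\mathbb Q[N]$. So $\operatorname{Lie}\mathsf U$ acts by
$$z\longmapsto\sum_{j=1}^3\xi_j(z)N^j,\qquad \xi_j\in K_{2j-1}(k)_{\mathbb Q}.\tag{6}$$
Thus isomorphism classes of principal pairs correspond bijectively to triples $(\xi_1,\xi_2,\xi_3)$. This correspondence is compatible with change of field.

**Proposition 4.1.** *There are a principal pair $(M,N)$ over $\mathbb Q$ and a finite Galois extension $k/\mathbb Q$ with the following properties.*

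*(a) The Hodge realisation of $M$ is a substructure of $H^3_{\lim}$ with underlying complex space $\mathcal V_0\otimes\mathbb C$, and $N=\pm R$ on it.*

*(b) For every odd $p$ there is a character $\epsilon_p$ of $\mathrm{Gal}(k/\mathbb Q)$ such that $V_p\cong M_p\otimes\epsilon_p$. Here $M_p$ is the $p$-adic realisation, and $N$ corresponds to $\pm$ the logarithm of monodromy.*

*Proof.* By Theorem B, there is a finite Galois extension $k$ over which $e\Psi$ is mixed Tate. Put $\mathsf H=H^3(e\Psi_k)\in MT(k)$. Lemma 3.1 gives its realisations. Its degrees lie in $[0,3]$, and $\mathrm{gr}^3\mathsf H$ is a line.

For odd $p$ and $j\geq1$, the maps
$$K_{2j-1}(k)\otimes\mathbb Q_p\to H^1(k,\mathbb Q_p(j))$$
are injective, by Kummer theory and Soulé's theorem [So]. It follows that the Galois image is Zariski dense in $(\mathbb G_m\ltimes\mathsf U)_{\mathbb Q_p}$. Indeed, its closure surjects onto $\mathbb G_m$, and by injectivity its unipotent radical surjects onto $\mathsf U^{\rm ab}$.

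So $V_p\subset\mathsf H_p$ corresponds to a graded $\mathsf U$-stable subspace of $\mathrm{gr}\,\mathsf H\otimes\mathbb Q_p$. This subspace has dimension four, is stable under $N$, and has $N^3\neq0$. It must therefore be
$$\bigoplus_{j=0}^3N^j\mathrm{gr}^3\mathsf H\otimes\mathbb Q_p.$$
This subspace is rational and independent of $p$. It defines a principal subobject $M'\subset\mathsf H$ with $M'_p=V_p$ for all odd $p$.

The Hodge realisation of $M'$ has $F^3\ne0$, so it contains $\omega_0$. It is stable under $R$ and has dimension four. So it equals $\mathcal V_0\otimes\mathbb C$.

The pair $(e\Psi,N)$ is defined over $\mathbb Q$, and the construction of $M'$ is canonical. Hence the classes $\xi_j(M')$ are Galois invariant, and so lie in $K_{2j-1}(\mathbb Q)_{\mathbb Q}$. They define a principal pair $M$ over $\mathbb Q$ with $M_k\cong M'$.

Finally, the $\mathrm{Gal}(\bar{\mathbb Q}/k)$-equivariant maps $M_p\to V_p$ that commute with $N$ form a line. The group $\mathrm{Gal}(k/\mathbb Q)$ acts on this line through the required character $\epsilon_p$. ∎

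## 5. Frobenius at the tangential base point

Spread out the semistable model and the subbundle $\mathcal V$. For large $p$, logarithmic crystalline cohomology [HK] gives a horizontal isomorphism
$$\Phi:\sigma^*\mathcal H\to\mathcal H\quad\text{over }\mathcal O_p,\qquad\sigma(t)=t^p.$$
Its pull-back to the log point is an automorphism $\Phi_0$ of $\mathcal H_0\otimes\mathbb Q_p$ with $R\Phi_0=p\Phi_0R$. This is the Frobenius at the tangential base point in the sense of [Un, §3]. In this section we omit $\otimes\,\mathbb Q_p$ from the notation.

A formal horizontal map between constant connections with nilpotent residues is constant. Hence
$$\Phi=P(t)\,\Phi_0\,P(t^p)^{-1}.\tag{7}$$
By Dwork's usual argument, (7) implies that $P$ converges on $|t|<1$.

We take $p$ odd and unramified in $k$. We also require that $\xi_1\in\mathbb Q^\times\otimes\mathbb Q$ have valuation zero at $p$. Then $M$ is unramified at $p$, so $M_p$ is crystalline [CU].

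**Proposition 5.1.** *The map $\Phi_0$ preserves $\mathcal V_0$. For some $\eta\in\mathbb Z_p^\times$ there is an isomorphism*
$$(\mathcal V_0,\ \eta^{-1}\Phi_0,\ \pm R)\cong(D_{\rm cris}(M_p),\ \varphi,\ N)$$
*that sends $\omega_0$ into $\mathrm{Fil}^3$.*

*Proof.* Put $G_p=\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$. Let $\rho_{\rm tan}$ be its crystalline representation on $V_p$. Let $\kappa:G_p\to\mathbb Z_p(1)$ be the Kummer cocycle of $p$.

The fibre at the tangent vector $p^n\partial/\partial t$ is the representation $g\mapsto\exp(\pm n\kappa(g)N)\rho_{\rm tan}(g)$. Let $\rho$ denote this representation for $n=1$. Put
$$n_\nu=1+p^\nu,\qquad t_\nu=p^{n_\nu}.$$
Then $t_\nu\to0$ and $n_\nu\to1$ in $\mathbb Q_p$. Let $\rho_\nu$ be the fibre of $V\otimes\mathbb Q_p$ at the ordinary point $t_\nu$. We form $D_{\rm st}$ using the branch $\log p=0$.

**Step 1: in suitable bases, $\rho_\nu\to\rho$ uniformly.**

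Choose a lattice in the local system and reduce it modulo $p^m$. The punctured henselian disc at $0$ and $\mathbb G_m$ have the same fundamental group. So, on a punctured étale neighbourhood of $0$, the reduced local system is isomorphic to one defined on $\mathbb G_m$. The neighbourhood can be chosen with trivial residue extension at $0$.

By Hensel's lemma, every sufficiently small $a\in\mathbb Q_p^\times$ lifts to this neighbourhood. The fibre at $a$ then agrees modulo $p^m$ with the fibre at $a\,\partial/\partial t$. Take $a=t_\nu$ and use $n_\nu\to1$.

**Step 2: $D_{\rm st}(\rho)$ is $D_{\rm cris}(\rho_{\rm tan})$, with monodromy operator $\pm N$.**

Write $B_{\rm st}=B_{\rm cris}[u]$ with $u=\log[p^\flat]$. Then $g(u)=u+\kappa(g)$ and $\varphi(u)=pu$. For our branch, $u\in\mathrm{Fil}^1$.

The map $d\mapsto\exp(\mp uN)d$ therefore sends $D_{\rm cris}(\rho_{\rm tan})$ isomorphically to $D_{\rm st}(\rho)$. It respects Frobenius and the filtration, and it turns $d/du$ into $\mp N$.

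In particular, $\rho$ has Hodge weights $0,1,2,3$. Since $N$ has one Jordan block, the subrepresentations of $\rho$ form a chain. Its unique simple quotient has weight 3.

**Step 3: computation of $D_{\rm st}(\rho_\nu)$.**

Write $n=n_\nu$. The model over $\mathbb Z_p$ obtained by setting $t=p^n$ has local equations $x_1\cdots x_l=p^n$. It is proper, vertical, log smooth and of Cartier type.

The semistable comparison theorem holds for such models [Ni]. It identifies $D_{\rm st}(H^3_{\text{ét}})$ with Hyodo–Kato cohomology. The filtration is pulled back from de Rham cohomology by the Hyodo–Kato isomorphism for the uniformiser $p$.

We compute this cohomology using the lift given by $t=s^n$, with Frobenius $s\mapsto s^p$. The Hyodo–Kato cohomology is the fibre at $s=0$. So it is $\mathcal H_0$, with Frobenius $\Phi_0$ and monodromy operator $\pm nR$.

By construction [HK, §§4–5], the Hyodo–Kato isomorphism is the value at $s=p$ of the unique Frobenius-equivariant section of the restriction to $s=0$. By (7), this section is $P(s^n)$. Thus
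$$D_{\rm st}\big(H^3_{\text{ét}}(X_{t_\nu})\big)=\big(\mathcal H_0,\ \Phi_0,\ \pm n_\nu R,\ P(t_\nu)^{-1}F^\bullet\big).$$
The module $D_{\rm st}(\rho_\nu)$ is a four-dimensional subobject.

The Sen polynomial depends continuously on the representation [BC, §7.1]. The Hodge weights of $\rho_\nu$ are integers in $[0,3]$. So, by Steps 1 and 2, they equal $0,1,2,3$ for large $\nu$.

Put $w_{j,\nu}=(P^{-1}\theta^j\omega)(t_\nu)\in\mathcal V_0$. Then $w_{j,\nu}\to R^j\omega_0$. By Griffiths transversality, $w_{j,\nu}\in\mathrm{Fil}^{3-j}$.

The step $\mathrm{Fil}^3$ of the whole module is the line spanned by $w_{0,\nu}$. Since $\rho_\nu$ has weight 3, the subobject $D_{\rm st}(\rho_\nu)$ contains this vector. For large $\nu$, the vector generates $\mathcal V_0$ under $R$. Comparing dimensions gives
$$D_{\rm st}(\rho_\nu)=\mathcal V_0,\qquad \mathrm{Fil}^i=\operatorname{span}(w_{0,\nu},\dots,w_{3-i,\nu}).$$

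In particular, $\Phi_0$ preserves $\mathcal V_0$. By $R\Phi_0=p\Phi_0R$, its eigenvalues there are $\eta,\eta p,\eta p^2,\eta p^3$, where $\eta$ is the eigenvalue on $R^3\omega_0$. Weak admissibility shows that $\eta$ is a unit.

The modules $D_{\rm st}(\rho_\nu)$ thus converge to
$$D_\infty=\big(\mathcal V_0,\ \Phi_0,\ \pm R,\ \mathrm{Fil}^i=\operatorname{span}(\omega_0,\dots,R^{3-i}\omega_0)\big).$$

**Step 4: passage to the limit.**

Let $\mathcal D$ be the category of filtered $(\varphi,N)$-modules $D=\bigoplus_{i=0}^3D_i$ such that $\varphi=\eta p^i$ on $D_i$ and
$$D=\mathrm{Fil}^i\oplus\bigoplus_{l<i}D_l\quad\text{for all }i.$$
It contains $D_\infty$, and it contains $D_{\rm st}(\rho_\nu)$ for large $\nu$. Its objects are iterated extensions of weakly admissible modules of rank one. So they are admissible [CF].

The filtration on such a module is uniquely of the form $\mathrm{Fil}^i=(1+w)\bigoplus_{l\ge i}D_l$, where $w$ strictly lowers degrees. Morphisms are the graded maps that commute with $w$ and $N$. Hence $\mathcal D$ is the category of finite-dimensional modules over the path algebra $\Lambda$ of a finite quiver without oriented cycles.

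The functor $V_{\rm st}$ is exact and preserves dimensions. An exact linear functor from $\Lambda$-modules to vector spaces is represented by a projective module. It is therefore determined by its dimensions on the simple modules.

So the underlying vector space of $V_{\rm st}(D)$ is functorially isomorphic to $D$. The group $G_p$ then acts through a single homomorphism $G_p\to\Lambda^\times$. It follows that the representations
$$\rho'_\nu=V_{\rm st}(D_{\rm st}(\rho_\nu))$$
on the fixed space $\mathcal V_0$ converge pointwise to $\rho'=V_{\rm st}(D_\infty)$.

Choose isomorphisms $\rho'_\nu\to\rho_\nu$, scaled to have matrix norm one. By compactness and Step 1, a subsequence converges to a nonzero equivariant map $\rho'\to\rho$.

As for $\rho$, the unique simple quotient of $\rho'$ has weight 3. So the image of this map has a constituent of weight 3. No proper subrepresentation of $\rho$ has such a constituent. The map is therefore an isomorphism.

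Thus $D_\infty\cong D_{\rm st}(\rho)$. Apply Step 2 and remove the unramified twist $\epsilon_p$. ∎

**Corollary 5.2.** *For these $p$, the operator $L$ has a unique Frobenius structure. It satisfies*
$$\alpha(pR)\,\omega_0=\eta p^3\,\Phi_0^{-1}\omega_0.\tag{8}$$

*Proof.* By (7) and Proposition 5.1, $\Phi$ preserves $\mathcal V$.

A Frobenius structure is the same as a normalised horizontal map $\mathcal V\to\sigma^*\mathcal V$, through the rule $\omega\mapsto\mathcal A(\sigma^*\omega)$. The residue on $\sigma^*\mathcal V$ is $pR$, so this map sends $\omega_0$ to $\alpha(pR)\omega_0$. The map $\eta p^3\Phi^{-1}$ gives existence and (8).

For uniqueness, we show that the horizontal endomorphisms of $\mathcal V$ over $\mathcal O_p$ are scalars. Evaluation at $0$ embeds them in $\mathbb Q_p[R]$. They are stable under $g\mapsto\Phi\,\sigma^*(g)\,\Phi^{-1}$, which multiplies $R^j$ by $p^{-j}$.

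So if there were a nonscalar one, there would be a nonzero $g$ with
$$\Phi\,\sigma^*(g)=p^{-j}g\,\Phi\quad\text{for some }j>0.$$
At each Teichmüller point of the smooth locus, Frobenius is pure of weight 3, by Deligne and Katz–Messing. Hence $g$ vanishes at infinitely many points, and so $g=0$. This is a contradiction. ∎

## 6. Proof of Theorem A

### 6.1. Universal formulas

We keep the semistability assumption for the moment.

For a mixed Tate motive over $\mathbb Q$, the spaces $F^i\cap W_{2i}$ identify its complex realisation with $\mathrm{gr}\otimes\mathbb C$. There is one element $u_\infty\in\mathsf U(\mathbb C)$ such that the rational structure is always
$$u_\infty\bigoplus_i(2\pi \sqrt{-1})^{-i}\,\mathrm{gr}^i;$$
see [DG, §2]. By (6), $u_\infty$ acts on $M$ as $\exp\big(\sum_j\xi_j(\log u_\infty)N^j\big)$.

By Proposition 4.1(a), the rational structure on $\mathcal V_0\otimes\mathbb C$ is therefore a scalar multiple of
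$$\mathbb Q[2\pi iR]\,e^{-\beta(R)}\omega_0,\qquad\beta(x)=\sum_{j=1}^3\ell_{j,\infty}(\xi_j)x^j.\tag{9}$$
Here $\ell_{j,\infty}(\xi)=\pm\xi(\log u_\infty)$. The rational structure determines the coefficient of $x^j$ in $\beta$ exactly modulo $(2\pi i)^j\mathbb Q$. We regard $\ell_{j,\infty}$ as a map to $\mathbb C/(2\pi i)^j\mathbb Q$.

By (5), the periods of $\omega$ have, up to a common factor, the basis
$$(2\pi i)^{-j}[x^j]\big(e^{\beta(x)}y(t,x)\big),\qquad 0\le j\le3.\tag{10}$$

For mixed Tate motives unramified at $p$, the spaces $\mathrm{Fil}^i\cap W_{2i}$ similarly identify $D_{\rm cris}$ with $\mathrm{gr}\otimes\mathbb Q_p$. The operator $u_p=\varphi^{-1}\circ p^{\deg}$ is a unipotent tensor automorphism of this fibre functor. Equations (6) and (8) and Proposition 5.1 give
$$\log\alpha(x)=\sum_{j=1}^3\ell_{j,p}(\xi_j)x^j,\qquad\ell_{j,p}(\xi)=\pm p^{-j}\xi(\log u_p).\tag{11}$$

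The maps $\ell_{j,\infty}$ and $\ell_{j,p}$ are $\mathbb Q$-linear and independent of the family. The map $\ell_{j,p}$ is defined on the classes unramified at $p$.

### 6.2. Removing semistability

After a base change $t=s^m$ there is a projective semistable model over $\mathbb Q$. This is the toroidal construction of [KKMS], applied to a simple normal crossings model over $\mathbb Q$.

The new operator again has the form (1), with standard solutions $y(s^m,x/m)$. By (7), the coefficients $A'_j$ of its Frobenius structure are power series in $s^m$. So $A_j(t)=m^jA'_j(s)$ defines a Frobenius structure on $L$. It is unique, because Frobenius structures pull back.

The base change replaces $\alpha(x)$ and $\beta(x)$ by $\alpha(x/m)$ and $\beta(x/m)$. Define $\xi_j$ for $X$ to be $m^j$ times the class of the new family. Then (9)–(11) hold for every family in Theorem A, with (11) valid for all but finitely many $p$.

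### 6.3. Evaluating the universal maps

We have $K_1(\mathbb Q)_{\mathbb Q}=\mathbb Q^\times\otimes\mathbb Q$. By Borel's theorem,
$$K_3(\mathbb Q)_{\mathbb Q}=0,\qquad\dim K_5(\mathbb Q)_{\mathbb Q}=1.$$
So $\xi_2=0$. It remains to evaluate $\ell_{1,\bullet}$ and $\ell_{3,\bullet}$ on bases.

**Degree three.** Consider the Dwork quintic $t\sum_{i=0}^4 X_i^5=\prod_{i=0}^4 X_i$. It satisfies (T), with $e$ the average over its diagonal symmetry group. Its operator is
$$\theta^4-(5t)^5(\theta+1)(\theta+2)(\theta+3)(\theta+4).$$
Its periods are given by (10) with
$$e^{\beta(x)}=\frac{\Gamma(1+x)}{\Gamma(1+x/5)^5}=\exp\Big(\tfrac25\zeta(2)x^2-\tfrac8{25}\zeta(3)x^3\Big);$$
see [COGP, Ir]. For $p>5$, [BV, Theorem 1.4] gives a Frobenius structure with
$$\alpha(x)=1-\tfrac8{25}\zeta_p(3)x^3 .$$
By uniqueness, it agrees with ours for large $p$. So the class $\xi_3^\circ$ of the quintic satisfies
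$$\ell_{3,\infty}(\xi_3^\circ)=-\tfrac8{25}\zeta(3),\qquad\ell_{3,p}(\xi_3^\circ)=-\tfrac8{25}\zeta_p(3).\tag{12}$$
Since $\zeta(3)\notin(2\pi i)^3\mathbb Q$, the class $\xi_3^\circ$ is nonzero. It is therefore a basis of $K_5(\mathbb Q)_{\mathbb Q}$.

**Degree one.** For a prime number $b$, pull the quintic back by $t\mapsto bt$. The standard solutions become $b^{-x}y(bt,x)$. So $\beta(x)$ increases by $x\log b$.

For large $p\neq b$, put $\lambda=(1-p^{-1})\log_pb$. Taylor's formula gives, for every solution $y$,
$$e^{\lambda\theta}\big(y(bt^p)\big)=y\big((bt)^p\big).$$
The series $e^{\lambda\theta}\sigma^*\omega=\sigma^*(e^{p\lambda\theta}\omega)$ converges over $\mathcal O_p$, because $p\lambda\in p\mathbb Z_p$.

The new Frobenius structure is thus $\big(\sum_jA_j(bt)\theta^j\big)e^{\lambda\theta}$, reduced using the differential equation. At $t=0$ this multiplies $\alpha(x)$ by $e^{\lambda x}$. This is the analogue of the change of tangential base point in [Un, §7.4].

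The class $\xi_1^{(b)}$ of the pulled-back family therefore satisfies
$$\ell_{1,\infty}(\xi_1^{(b)})=\log b,\qquad\ell_{1,p}(\xi_1^{(b)})=(1-p^{-1})\log_pb.\tag{13}$$
The period of a Kummer motive is a logarithm, so $\ell_{1,\infty}=\pm\log$ on $\mathbb Q^\times\otimes\mathbb Q$. Hence the classes $\xi_1^{(b)}$ form a basis.

**Conclusion.** For the given family, write
$$\xi_1=\sum_bq_b\,\xi_1^{(b)},\qquad\xi_3=q\,\xi_3^\circ,$$
with rational coefficients, only finitely many of them nonzero. Put
$$c=\prod_bb^{q_b},\qquad r=-\tfrac{8}{25}\,q.$$
Substituting (12) and (13) into (9) and (11) gives
$$\beta(x)=x\log c+r\zeta(3)x^3$$
and, for all but finitely many $p$,
$$\log\alpha(x)=(1-p^{-1})\log_p(c)\,x+r\zeta_p(3)x^3.$$
Together with (10), these are assertions (a) and (b). ∎
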